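# Heat kernel stability for arbitrary stable jump measures: the Kassmann–Kim–Kumagai conjecture and its hypoelliptic extension

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove a conjecture of Kassmann, Kim and Kumagai: if the jump measure of a symmetric Markov process is comparable to that of a non-degenerate stable process, then the two heat kernels are comparable. The spectral measure is arbitrary, and the constant does not depend on it. The theorem also allows time-dependent coefficients, direction-dependent orders, and degenerate noise with a linear drift. In particular, it gives the sharp lower bound for nonlocal kinetic equations with rough kernels. We also show that in $\mathbb R^d$ all these kernels are comparable to the contribution of at most $d$ large jumps.

## 1. Introduction

### 1.1 The problem and the best previous results

Kassmann, Kim and Kumagai [KKK] proposed the following nonlocal analogue of Aronson's theorem.

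**Conjecture.** *Let $Z$ be a non-degenerate $\alpha$-stable process in $\mathbb R^d$ with Lévy measure $\nu$. Let $X$ be a symmetric Markov process whose Dirichlet form has a symmetric jump intensity $J(x,dy)\asymp\nu(x-dy)$. Then the heat kernel of $X$ is comparable to that of $Z$.*

To my knowledge, the conjecture has been proved only for special measures:

* the isotropic measure (Chen–Kumagai [CK]);
* the measure carried by the coordinate axes (lower bound by Xu [X], upper bound in [KKK]; see [KW, KK] for variants);
* the isotropic measure restricted to finitely many symmetric cones (Kang [Ka]).

These proofs use the explicit shape of the model kernel. For a general spectral measure that shape is very irregular. Watanabe [W] studies its decay along rays, and Forsström–Steif [FS] relate tail probabilities to the number of jumps needed to reach a set.

The same question arises for the kinetic operator $\partial_t+v\cdot\nabla_x+(-\Delta_v)^{\alpha/2}$. Its kernel was estimated sharply by Hou–Zhang [HZ] and, in one space dimension, by Grube [G]. For rough kernels, Auscher–Imbert–Niebel [AIN] constructed the solution operators, and Loher [L] obtained non-sharp polynomial upper bounds and exponential lower bounds. Auscher–Niebel [AN] recently proved the sharp upper bound. I know of no matching lower bound. For longer Kolmogorov chains with stable noise, see Huang–Menozzi [HM].

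### 1.2 Results

Fix $0<\alpha_-\le\alpha_+<2$ and $K,\Lambda\ge1$. Let $\mathbb S$ be the unit sphere of $\mathbb R^d$. Call a measure $\nu$ *admissible* if

$$\int F\,d\nu=\int_{\mathbb S}\int_{\mathbb R}F(r\theta)\,k(r\theta)\,dr\,\sigma(d\theta),\tag{1.1}$$

where $\sigma$ is any finite measure on $\mathbb S$, and $k$ is an even positive Borel function with $k=1$ on $\mathbb S$ and

$$K^{-1}\lambda^{-1-\alpha_+}\le\frac{k(\lambda h)}{k(h)}\le K\lambda^{-1-\alpha_-}\qquad(\lambda\ge1,\ h\ne0).\tag{1.2}$$

The symmetric $\alpha$-stable Lévy measures are those with $k(h)=|h|^{-1-\alpha}$.

A *$\Lambda$-coefficient* is a Borel function with $\Lambda^{-1}\le a(t,x,y)=a(t,y,x)\le\Lambda$. For a real $d\times d$ matrix $A$, consider

$$\partial_tu+\operatorname{div}(u\,Ax)=\mathrm{p.v.}\!\int\nabla_hu(t,x)\,a(t,x,x+h)\,\nu(dh),\qquad \nabla_hu(x):=u(x+h)-u(x).\tag{1.3}$$

A *solution* on $[s,t]$ is a function $u\in C([s,t];L^2)$ with $\nabla_hu\in L^2(d\tau\,dx\,\nu(dh))$ that satisfies (1.3) in distributions. Tested against $\phi$, the right side means $-\frac12\iint\nabla_hu\,\nabla_h\phi\;a\,\nu(dh)\,dx$.

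We assume the Kalman condition:

$$\text{no proper $A$-invariant subspace contains }\operatorname{supp}\nu.\tag{H}$$

It is necessary for the existence of a kernel. For $A=0$ it is non-degeneracy.

For $T>0$ let $\Pi_T=\int_0^T(e^{\tau A})_\#\nu\,d\tau$, and define the density $p_T$ by

$$\int e^{i\xi\cdot x}p_T(x)\,dx=\exp\Big(-\int(1-\cos\xi\cdot h)\,\Pi_T(dh)\Big).$$

When $a\equiv1$, the fundamental solution is $p_{t-s}(x-e^{(t-s)A}y)$. Let $D_T$ be the polar set of $\{\xi:\int1\wedge(\xi\cdot h)^2\,\Pi_T(dh)\le1\}$. It is the convex body of typical displacements. Let $M_T$ be the restriction of $\Pi_T$ to $\mathbb R^d\setminus D_T$.

**Theorem 1.1.** *Let $\nu$ be admissible, assume (H), and let $a$ be a $\Lambda$-coefficient. Let $T=t-s>0$, and suppose that $TA$ has spectral radius at most $\varrho$. Then (1.3) has a unique solution for every $u(s)\in L^2$. The map $u(s)\mapsto u(t)$ has a kernel $\Gamma(t,x;s,y)$ that is Hölder continuous in $(x,y)$, and for all $x,y$,*

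$$C^{-1}p_T(x-e^{TA}y)\le\Gamma(t,x;s,y)\le C\,p_T(x-e^{TA}y).\tag{1.4}$$

*Moreover, for all $x$,*

$$p_T(x)\asymp_C\frac1{|D_T|}\sum_{n=0}^{d}M_T^{*n}\big(x+2d\,D_T\big).\tag{1.5}$$

*The constant $C$ depends only on $d,\alpha_\pm,K,\Lambda,\varrho$. In particular, for nilpotent $A$ one constant works for all times.*

The sum in (1.5) cannot stop at $d-1$, as the measure on the coordinate axes shows.

**Corollary 1.2 (the conjecture).** *Let $\nu$ be the Lévy measure of any non-degenerate symmetric $\alpha$-stable process $Z$. Let $J(x,dy)\,dx$ be symmetric, with $\Lambda^{-1}\nu(x-dy)\le J(x,dy)\le\Lambda\nu(x-dy)$. Then the Dirichlet form $\frac12\iint(u(y)-u(x))^2J(x,dy)\,dx$ on $H^{\alpha/2}$ has a heat kernel, and*

$$C^{-1}p^Z_t(x,y)\le p^X_t(x,y)\le C\,p_t^Z(x,y)\qquad(t>0,\ x,y\in\mathbb R^d),$$

*with $C=C(d,\alpha,\Lambda)$.*

To deduce this, take $A=0$ and let $a$ be the Radon–Nikodym derivative of $J(x,dy)\,dx$ with respect to $\nu(x-dy)\,dx$. Orbits of the semigroup are solutions of (1.3). Remark 6.3 treats non-symmetric strictly stable $Z$.

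**Corollary 1.3 (rough kinetic equations).** *Let $J(t,x,v,v')$ be measurable, symmetric in $v,v'\in\mathbb R^n$, and comparable to $|v-v'|^{-n-\alpha}$. The fundamental solution of*

$$(\partial_t+v\cdot\nabla_x)f=\mathrm{p.v.}\!\int\big(f(v')-f(v)\big)J\,dv'$$

*satisfies, for all $T=t-s>0$,*

$$\Gamma(t,x,v;s,y,w)\asymp T^{-n-2n/\alpha}\,\mathcal N\Big(\frac{x-y-Tw}{T^{1+1/\alpha}},\frac{v-w}{T^{1/\alpha}}\Big),$$

*where $\mathcal N(x,v)=(1+|x|+|v|)^{-1-n-\alpha}\big(1+\min_{0\le\tau\le1}|x-\tau v|\big)^{1-n-\alpha}$.*

Here $A(x,v)=(v,0)$. The corollary combines (1.4) with [HZ, Theorem 1.1], which is the same estimate for $J=|v-v'|^{-n-\alpha}$. The upper bound is the theorem of [AN], and the lower bound is new.

**Corollary 1.4 (all symmetric stable densities).** *A non-degenerate symmetric $\alpha$-stable density with spectral measure $\sigma$ satisfies*

$$p(x)\asymp\int_{\mathbb S\times\dots\times\mathbb S}\int_{\mathbb R^d}\mathbf 1\Big\{\Big|x-\sum_{i=1}^dr_i\theta_i\Big|<1\Big\}\prod_{i=1}^d\frac{dr_i\,\sigma(d\theta_i)}{(1+|r_i|)^{1+\alpha}},$$

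*with constants depending on $d,\alpha,\sigma$.*

Theorem 1.1 also covers kinetic equations with singular jump measures, Kolmogorov chains of any length, and jumps of a different order $\alpha_i$ along each coordinate axis.

### 1.3 Method

Grube [G] integrates the symbol along Fourier characteristics, writes the kernel as $\mathcal F^{-1}e^{-\varphi}$, and deforms the Fourier integral into the complex domain. He finds that in the phase plane the tails are governed by just two powers, $\varphi$ and $\varphi^2$. Our proof for rough coefficients resembles this analysis in three ways.

* Integrating in time along each Fourier characteristic gives inequality (2.3). This is the only hypoelliptic estimate we need.
* For small jumps the symbol is entire. A complex shift of the frequency then corresponds to Davies' exponential weight.
* For large jumps we expand in powers. In $\mathbb R^d$ the first $d$ powers dominate all others (Lemma 3.2).

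The splitting into small and large jumps is due to Meyer [M] and is used in [W, HZ, AN]. Bounds by infinite series of convolution powers appear in [KnK]. What makes the splitting work for singular measures is Lemma 2.2: a large jump only translates the coefficient. Hence all large jumps can be pulled out of the evolution, leaving a single small-jump equation with a different time-dependent coefficient. No Harnack inequality or prior regularity theorem is used.

## 2. The evolution without drift

We write $B_r$ for the open ball of radius $r$ at the origin, $\mathsf T_zf=f(\cdot-z)$, and $\hat u$ for the unitary Fourier transform.

In this section *data* are a $\Lambda$-coefficient $a$ and a Borel family $(\nu_t)_{t\in[0,1]}$ of symmetric measures on $\mathbb R^d\setminus\{0\}$ with $\sup_t\int1\wedge|h|^2\,d\nu_t<\infty$. We consider (1.3) with $A=0$ and with $\nu_t$ in place of $\nu$. Put

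$$\mathcal E_t(u,v)=\frac12\iint\nabla_hu\,\nabla_hv\;a(t,x,x+h)\,\nu_t(dh)\,dx,$$

$$\psi_t(\xi)=\int(1-\cos\xi\cdot h)\,\nu_t(dh),\qquad\Psi_I=\int_I\psi_t\,dt.$$

By Plancherel's theorem,

$$\Lambda^{-1}\int\psi_t|\hat u|^2\le\mathcal E_t(u,u)\le\Lambda\int\psi_t|\hat u|^2.\tag{2.1}$$

A superscript $\varepsilon$ means that all jump measures are restricted to $\{|h|>\varepsilon\}$.

**Lemma 2.1.** *For $f\in L^2$ there is a unique solution $u(t)=P_{t,s}f$ with $u(s)=f$. The operators $P_{t,s}$ are positive, contract every $L^p$ norm, and satisfy $P_{t,\tau}P_{\tau,s}=P_{t,s}$. Their adjoints are the solution operators for the time-reversed data. Also $P^\varepsilon_{t,s}\to P_{t,s}$ strongly on $L^2$. Finally, for $I=[s,t]$,*

$$\|u(s)\|_2^2-\|u(t)\|_2^2=2\int_I\mathcal E_\tau(u,u)\,d\tau,\tag{2.2}$$

$$\sup_{\tau\in I}\int\frac{\Psi_I(\xi)}{1+\Psi_I(\xi)}\,|\hat u(\tau,\xi)|^2\,d\xi\le\Lambda\big(\|u(s)\|_2^2-\|u(t)\|_2^2\big).\tag{2.3}$$

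*Proof.* Let $u\in L^2(I\times\mathbb R^d)$ be a distributional solution of finite energy, not yet assumed continuous. Since $\psi_\tau(\xi)\le C(1+|\xi|^2)$, we may use test functions that are $H^1$ in $x$. Put $F(\tau,x,h)=a(\tau,x,x+h)\nabla_hu(\tau,x)$. Then

$$\partial_\tau\hat u(\tau,\xi)=-\frac12\int\hat F(\tau,\xi,h)\,(e^{-i\xi\cdot h}-1)\,\nu_\tau(dh).\tag{2.4}$$

By Cauchy–Schwarz, $|\partial_\tau\hat u|\le\psi_\tau^{1/2}G$, where $G^2=\frac12\int|\hat F|^2\,d\nu_\tau$. Note that $\int G^2\,d\xi\le\Lambda\mathcal E_\tau(u,u)$.

Thus for a.e. $\xi$ the function $\hat u(\cdot,\xi)$ is absolutely continuous. The oscillation of $w=|\hat u|^2$ over $I$ is at most

$$H(\xi)=\int_I(\psi_\tau w+G^2)\,d\tau,\qquad\text{and}\qquad\int H\,d\xi\le2\Lambda\int_I\mathcal E_\tau(u,u)\,d\tau.$$

In particular $\sup_\tau w$ is integrable in $\xi$, so $u\in C(I;L^2)$. Multiplying (2.4) by $\overline{\hat u}$ and integrating gives (2.2), and hence uniqueness.

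Next, multiply the inequality $w(\tau_0,\xi)\le w(\tau,\xi)+H(\xi)$ by $\psi_\tau(\xi)$ and integrate over $\tau\in I$. This gives $\Psi_I\,w(\tau_0,\cdot)\le(1+\Psi_I)H$, which proves (2.3).

For existence, consider the truncated generators $L^\varepsilon_t$. They are self-adjoint and bounded on every $L^p$, uniformly in $t$. They annihilate constants, and $L_t^\varepsilon+C_\varepsilon$ preserves positivity. So the Picard series defines operators $P^\varepsilon_{t,s}$ that preserve integrals and have the stated positivity, contraction, composition and adjoint properties.

Let $u^\varepsilon=P^\varepsilon_{\cdot,s}f$. By (2.2), $\mathbf 1_{|h|>\varepsilon}\nabla_hu^\varepsilon$ is bounded in $L^2(\nu_\tau(dh)\,dx\,d\tau)$. Also $\tau\mapsto\langle u^\varepsilon(\tau),\phi\rangle$ is equicontinuous for each $\phi\in H^1$. Along a subsequence, therefore, $u^\varepsilon(\tau)\rightharpoonup u(\tau)$ for every $\tau$, with $u$ weakly continuous. Moreover $\mathbf 1_{|h|>\varepsilon}\nabla_hu^\varepsilon\rightharpoonup\nabla_hu$, as one checks on each set $\{|h|>\varepsilon_0\}$.

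Thus $u$ is a solution, and by uniqueness the whole family converges. In the identity

$$\|u^\varepsilon(t)\|_2^2+2\int_s^t\mathcal E^\varepsilon_\tau(u^\varepsilon,u^\varepsilon)\,d\tau=\|f\|_2^2$$

both terms are weakly lower semicontinuous, and $u$ satisfies the same identity. Hence $\|u^\varepsilon(t)\|_2\to\|u(t)\|_2$, and the convergence is strong. The remaining properties pass to the limit. ∎

Now let $(\nu_t,a)$ and $(\nu'_t,a')$ be two sets of data, with solution operators $P$ and $P'$. Suppose that

$$a(t,x,x+h)\,\nu_t(dh)=a'(t,x,x+h)\,\nu'_t(dh)+b(t,x,x+h)\,\rho_t(dh).\tag{2.5}$$

Here $\rho_t$ is symmetric with mass at most $\bar\rho<\infty$, and $b$ is symmetric with $0<b_0\le b\le b_1$.

For $\omega=(t_1,h_1,\dots,t_n,h_n)$ with $s<t_1<\dots<t_n<t$, put $z_\omega(\tau)=\sum_{t_i\le\tau}h_i$. Let $P^\omega$ be the solution operator for the measures $\nu'_\tau$ and the coefficient

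$$a^\omega(\tau,x,y)=a'\big(\tau,\,x+z_\omega(\tau),\,y+z_\omega(\tau)\big).$$

This coefficient has the same bounds as $a'$, whatever $n$ and $\omega$ are. For nonnegative $f,g\in L^2$ put

$$S_n=\int_{s<t_1<\dots<t_n<t}\ \int\big\langle\mathsf T_{h_1+\dots+h_n}P^\omega_{t,s}f,\,g\big\rangle\prod_{i=1}^n\rho_{t_i}(dh_i)\,dt_i,\qquad S_0=\langle P'_{t,s}f,g\rangle.$$

Under $\omega\mapsto h_1+\dots+h_n$, the measure of integration has image $\frac1{n!}\big(\int_s^t\rho_\tau\,d\tau\big)^{*n}$.

**Lemma 2.2 (jumps translate the coefficient).** *We have*

$$e^{-b_1\bar\rho}\sum_{n\ge0}b_0^nS_n\le\langle P_{t,s}f,g\rangle\le\sum_{n\ge0}b_1^nS_n.$$

*If the operators $P'$ preserve integrals, then so do the operators $P$.*

*Proof.* Let $V_\tau u(x)=\int\nabla_hu(x)\,b(\tau,x,x+h)\,\rho_\tau(dh)$. This operator is bounded on $L^1$ and $L^2$. For every constant $\beta\ge0$, Duhamel's formula

$$e^{\beta(t-s)}P_{t,s}=P'_{t,s}+\int_s^tP'_{t,\tau}(V_\tau+\beta)\,e^{\beta(\tau-s)}P_{\tau,s}\,d\tau$$

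holds for truncated data. It passes to the limit by strong convergence. Since $\int V_\tau u=0$, the last assertion follows.

For $u\ge0$ we have

$$V_\tau u\le b_1\int\mathsf T_hu\,\rho_\tau(dh),\qquad(V_\tau+b_1\bar\rho)u\ge b_0\int\mathsf T_hu\,\rho_\tau(dh).$$

Iterate Duhamel's formula, with $\beta=0$ for the upper bound and $\beta=b_1\bar\rho$ for the lower bound. The remainders are $O(C^n/n!)$. We obtain the claimed inequalities, with the operator in $S_n$ replaced by

$$P'_{t,t_n}\mathsf T_{h_n}P'_{t_n,t_{n-1}}\cdots\mathsf T_{h_1}P'_{t_1,s}.$$

Now $\mathsf T_{-z}P'\,\mathsf T_z$ is the solution operator for the coefficient $a'(\tau,x+z,y+z)$. Moving all translations to the left turns this product into $\mathsf T_{h_1+\dots+h_n}P^\omega_{t,s}$. ∎

## 3. At most $d$ jumps matter

Let $(\nu_t)_{t\in[0,1]}$ be admissible measures whose polar data $(\sigma_t,k_t)$ are jointly Borel. Call the family *$\kappa$-normalised* if, for all $t$, $\xi$ and all intervals $I\subset[0,1]$,

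$$\sigma_t(\mathbb S)\le\kappa,\qquad\int_I\int_{\mathbb S}(\xi\cdot\theta)^2\,\sigma_t(d\theta)\,dt\ge\kappa^{-1}|I|^\kappa|\xi|^2.\tag{3.1}$$

This class is invariant under time reversal. **In Sections 3–5 the family is $\kappa$-normalised. Constants depend only on $d,\alpha_\pm,K,\Lambda,\kappa$ and on parameters named in the statements.**

By (1.2),

$$\begin{aligned}K^{-1}|h|^{-1-\alpha_-}&\le k_t(h)\le K|h|^{-1-\alpha_+}&&(|h|\le1),\\ K^{-1}|h|^{-1-\alpha_+}&\le k_t(h)\le K|h|^{-1-\alpha_-}&&(|h|\ge1).\end{aligned}\tag{3.2}$$

Let $\nu_t^0$ and $\mu_t$ be the restrictions of $\nu_t$ to $\{|h|\le1\}$ and $\{|h|>1\}$. Let $\pi_t=k_t^{-1}\nu_t^0$. This is the image of $\mathbf 1_{[-1,1]}(r)\,dr\,\sigma_t(d\theta)$ under $(r,\theta)\mapsto r\theta$. Define

$$\pi_I=\int_I\pi_t\,dt,\qquad\mu=\int_0^1\mu_t\,dt,\qquad m=\mu+\pi_{[0,1]},\qquad W=m^{*d}*\mathbf 1_{B_1}.$$

The measure $m$ has bounded mass and a bounded moment of order $\alpha_-/2$.

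**Lemma 3.1.** *For $\ell,R>0$ there are $j\in\mathbb N$ and $c>0$ such that $\pi_I^{*j}\ge c\,\mathbf 1_{B_R}\,dx$ whenever $|I|\ge\ell$.*

*Proof.* Put $\sigma_I=\int_I\sigma_t\,dt$. Expanding the determinant and using (3.1),

$$\int\det(\theta_1,\dots,\theta_d)^2\,d\sigma_I^{\otimes d}=d!\,\det\int\theta\theta^{\top}\,d\sigma_I\ge c.$$

Since $|\det|\le1$ and $\sigma_I(\mathbb S)\le\kappa$, we have $|\det|\ge c'$ on a set of $\sigma_I^{\otimes d}$-measure at least $c'$.

For a tuple in this set, consider the image of Lebesgue measure on $[-1,1]^d$ under $r\mapsto\sum r_i\theta_i$. It has density at least $1$ on a ball $B_{r_0}$, with $r_0=r_0(c',d)$. Hence $\pi_I^{*d}\ge c'\mathbf 1_{B_{r_0}}dx$. A sufficiently high convolution power of $\mathbf 1_{B_{r_0}}$ is bounded below on $B_R$. ∎

The next lemma is a version for measures of Carathéodory's theorem on conical hulls.

**Lemma 3.2.** *$m^{*(d+1)}\le C\,m^{*d}$ as measures.*

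*Proof.* The measure $m$ is the image of $w_{t,\theta}(r)\,dr\,\sigma_t(d\theta)\,dt$ under $(r,\theta,t)\mapsto r\theta$, where $w_{t,\theta}(r)=k_t((1\vee|r|)\theta)$. By (1.2), each such $w$ satisfies

$$\int_{\mathbb R}w\le C,\qquad w(r)\le8K\,w(r')\quad\text{if }|r'|\le2|r|.\tag{3.3}$$

Fix $(t_i,\theta_i)$ for $i=0,\dots,d$, and write $w_i=w_{t_i,\theta_i}$. There is a nontrivial relation $\sum c_i\theta_i=0$. For each $j$ with $c_j\ne0$, let $\Omega_j$ be the set of $r\in\mathbb R^{d+1}$ at which $|r_j/c_j|$ is smallest among the ratios $|r_i/c_i|$ with $c_i\ne0$. These sets cover $\mathbb R^{d+1}$.

On $\Omega_j$ put $r_i'=r_i-r_jc_i/c_j$. Then

$$r_j'=0,\qquad|r_i'|\le2|r_i|,\qquad\sum_ir_i\theta_i=\sum_{i\ne j}r_i'\theta_i.$$

For fixed $r_j$, the map $(r_i)_{i\ne j}\mapsto(r_i')_{i\ne j}$ is a translation. Apply (3.3) to the factors with $i\ne j$, change variables, and integrate out $r_j$. For Borel $F\ge0$ this gives

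$$\int_{\Omega_j}F\Big(\sum_ir_i\theta_i\Big)\prod_iw_i(r_i)\,dr_i\le C\int_{\mathbb R^d}F\Big(\sum_{i\ne j}r_i'\theta_i\Big)\prod_{i\ne j}w_i(r_i')\,dr_i'.$$

So the integral over $\mathbb R^{d+1}$ is bounded by the sum of the right sides over all $j=0,\dots,d$. Integrate this bound against $\prod_i\sigma_{t_i}(d\theta_i)\,dt_i$. ∎

**Lemma 3.3.** *There is a constant $\eta_0$ such that, for all $x,y$,*

$$m*W\le CW,\qquad W(x+y)\le e^{\eta_0(1+|y|)}W(x),\qquad W(x)\ge c\,e^{-\eta_0|x|}.$$

*Moreover $W\le C$ and $\int|x|^{\alpha_-/2}W\,dx\le C$.*

*Proof.* The first inequality follows from Lemma 3.2. By Lemma 3.1 with $R=3$, there is $j$ with $m^{*j}*\mathbf 1_{B_1}\ge c\mathbf 1_{B_2}$. For $|y|\le1$ we get

$$W(x+y)\le m^{*d}*\mathbf 1_{B_2}(x)\le C\,m^{*j}*W(x)\le CW(x).$$

Iteration gives the second inequality. The proof of Lemma 3.1 shows that $W(0)\ge c$, which gives the third. The last two bounds follow from those on $m$. ∎

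## 4. The small-jump kernel

Let $Q_{t,s}$ be the solution operators for $(\nu_t^0,a)$, where $a$ is any $\Lambda$-coefficient. Let $\psi_t^0$ be the symbol of $\nu_t^0$. By (3.2), $\psi_t^0(\xi)\le C|\xi|^2$. For $|\xi|\ge1$, keeping only the jumps with $|h|\le1/|\xi|$ gives

$$\psi_t^0(\xi)\ge c|\xi|^{\alpha_--2}\int(\xi\cdot\theta)^2\,\sigma_t(d\theta).$$

By (3.1), $\int_I\psi_t^0(\xi)\,dt\ge c|I|^\kappa|\xi|^{\alpha_-}$. This is at least $1$ when $|\xi|\ge N_I:=C|I|^{-\kappa/\alpha_-}$. So (2.3) gives, for every solution on $I=[s,t]$,

$$\sup_{\tau\in I}\int_{|\xi|>N_I}|\hat u(\tau,\xi)|^2\,d\xi\le2\Lambda\big(\|u(s)\|_2^2-\|u(t)\|_2^2\big).\tag{4.1}$$

**Proposition 4.1.** *For $t>s$, the operator $Q_{t,s}$ preserves integrals and has a bounded kernel $q_{t,s}$. If $t-s\ge\frac14$, then for every $\eta>0$,*

$$q_{t,s}(x,y)\le C_\eta\,e^{-\eta|x-y|}\quad\text{a.e.}$$

The proof follows the scheme of Nash [N], Davies [D] and Carlen–Kusuoka–Stroock [CKS]. Step 3 is a variant of the interpolation and iteration used in [AN].

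*Proof. Step 1: the uniform bound.* Let $f\in L^1\cap L^2$ with $\|f\|_1\le1$, and put $y(\tau)=\|Q_{\tau,s}f\|_2^2$. The frequencies $|\xi|\le N_I$ contribute at most $CN_I^d$ to $y$. So (4.1) gives, for $s\le s'<t'$,

$$y(t')\le\vartheta\,y(s')+C(t'-s')^{-\beta},\qquad\vartheta=\frac{2\Lambda}{1+2\Lambda},\quad\beta=\frac{d\kappa}{\alpha_-}.$$

Choose $\lambda\in(0,1)$ with $\vartheta\lambda^{-\beta}<1$, and iterate along the times $s+\lambda^j(t-s)$. Since $y$ is bounded, we get $y(t)\le C(t-s)^{-\beta}$.

The same bound holds for the adjoint. Composing over the two halves of $[s,t]$ gives $\|Q_{t,s}\|_{1\to\infty}\le C(t-s)^{-\beta}$. Hence $Q_{t,s}$ has a bounded nonnegative kernel, and by interpolation

$$\|Q_{t,s}\|_{p\to\infty}\le\big(C(t-s)^{-\beta}\big)^{1/p}.\tag{4.2}$$

*Step 2: weighted $L^p$ bounds.* For $X,Y\ge0$, $p\ge2$ and $\delta\in\mathbb R$,

$$e^\delta X^{p-1}Y+e^{-\delta}XY^{p-1}-X^p-Y^p\le p\,(\sinh\delta)^2(X^p+Y^p).\tag{4.3}$$

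To see this, assume $X\ge Y$ by symmetry. Put $E=(X-Y)(X^{p-1}-Y^{p-1})$ and $\Delta=X^{p-1}Y-XY^{p-1}$. The left side equals

$$(\cosh\delta-1)(X^{p-1}Y+XY^{p-1})+\Delta\sinh\delta-E.$$

The first term is at most $(\sinh\delta)^2(X^p+Y^p)$. Since $0\le\Delta\le X(X^{p-1}-Y^{p-1})$, the mean value theorem gives $\Delta^2\le(p-1)X^pE$. So the remaining terms sum to at most $\frac{p-1}4(\sinh\delta)^2X^p$. This proves (4.3).

For $\zeta\in\mathbb R^d$ let $Q^\zeta_{t,s}=e^{\zeta\cdot x}Q_{t,s}e^{-\zeta\cdot x}$. Take $f\ge0$ bounded with compact support, and put $v=e^{\zeta\cdot x}Q^\varepsilon_{t,s}(e^{-\zeta\cdot x}f)$. Then

$$\partial_tv(x)=\int\big(e^{-\zeta\cdot h}v(x+h)-v(x)\big)\,a(t,x,x+h)\,\nu_t^{0,\varepsilon}(dh).$$

The operator on the right is bounded on $L^p$. Multiply by $v^{p-1}$, integrate, symmetrise under $(x,h)\mapsto(x+h,-h)$, and use (4.3):

$$\frac1p\frac d{dt}\|v\|_p^p\le p\Lambda\|v\|_p^p\int\sinh^2(\zeta\cdot h)\,\nu_t^0(dh)\le C_\zeta\,p\,\|v\|_p^p.$$

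Gronwall's inequality, Fatou's lemma as $\varepsilon\to0$, and monotone convergence in $f$ give

$$\|Q^\zeta_{t,s}\|_{p\to p}\le e^{C_\zeta p(t-s)}\qquad(2\le p<\infty).\tag{4.4}$$

The case $p=2$, $\zeta=\pm e_i$ also shows that the functions $Q_{t,s}^\varepsilon f$ have uniformly small tails in $L^1$. Their integrals equal $\int f$, so $Q_{t,s}$ preserves integrals.

*Step 3: iteration.* For $f\ge0$, Cauchy–Schwarz gives $(Q^\zeta f)^2\le(Q^{2\zeta}f)(Qf)$. By (4.2) and (4.4), on a time interval of length $\ell$,

$$\|Q^\zeta\|_{p\to2p}\le e^{C_\zeta p\ell}\,(C\ell^{-\beta})^{1/(2p)}.$$

Let $t-s\ge\frac18$. Apply this bound with $p=2^j$ on consecutive intervals of lengths $3\cdot4^{-j}(t-s)$, for $j=1,\dots,n$. On the remaining interval, of length $4^{-n}(t-s)$, use (4.4) with $p=2^{n+1}$. The product of the constants is bounded independently of $n$. Hence $\|Q^\zeta_{t,s}\|_{2\to\infty}\le C_\zeta$.

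The same argument for the adjoint gives $\|Q^\zeta_{t,s}\|_{1\to2}\le C_\zeta$. So for $t-s\ge\frac14$ we have $q_{t,s}(x,y)\le C_\zeta e^{-\zeta\cdot(x-y)}$ a.e. Take $\zeta=\pm\eta\sqrt d\,e_i$. ∎

**Proposition 4.2.** *For every $R>0$, we have $q_{1,0}(x,y)\ge c_R>0$ for a.e. $(x,y)$ with $|x-y|\le R$.*

*Proof.* Constants in this proof may depend on $R$. The class of coefficients is translation invariant. So it suffices to prove $\langle Q_{1,0}f_0,g_0\rangle\ge c$ for all probability densities $f_0,g_0\in L^2$ supported in $B_R$.

Put $f_\tau=Q_{\tau,0}f_0$ and $g_\tau=Q_{1,\tau}^*g_0$. By Proposition 4.1, for $\tau\in[\frac14,\frac34]$ these are probability densities bounded by $Ce^{-2|x|}$. Let $C_1$ bound their $L^2$ norms.

*Step 1: many translates overlap.* For $\tau_1,\tau_2\in[\frac14,\frac34]$, the function $F(z)=\langle\mathsf T_zf_{\tau_1},g_{\tau_2}\rangle$ is a probability density bounded by $Ce^{-|z|}$. Choose a constant $R_0$ so that this forces $\int_{B_{R_0}}F\ge\frac12$. Since $F\le C$, there is a constant $c_0>0$ such that

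$$E=\{z\in B_{R_0}:F(z)\ge2c_0\}\quad\text{satisfies}\quad|E|\ge c_0.$$

*Step 2: a time interval with little dissipation.* Fix $n$ with $2C_1(2\Lambda C_1^2/n)^{1/2}\le c_0/2$. Divide $[\frac14,\frac34]$ into $n$ equal intervals. The function $\|g_\tau\|_2^2$ is monotone, so on one of these intervals, $I$, it changes by at most $C_1^2/n$.

Apply (4.1) to the time-reversed equation. For each $\tau\in I$ we can write $g_\tau=g^{\rm lo}+g^{\rm hi}$, where $g^{\rm lo}$ has Fourier support in $\{|\xi|\le N_I\}$ and

$$\|g^{\rm lo}\|_2\le C_1,\qquad2C_1\|g^{\rm hi}\|_2\le c_0/2.$$

Let $J=[\tau_1,\tau_2]\subset I$ have length $\ell$, and decompose $g_{\tau_2}$ in this way. Let $\tilde Q$ be the solution operator for $\nu_t^0$ and *any* $2\Lambda$-coefficient, with forms $\tilde{\mathcal E}_\tau$. Put $u(\tau)=\tilde Q_{\tau,\tau_1}f_{\tau_1}$. By Cauchy–Schwarz, (2.1) and (2.2), for every $z$,

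$$\big|\langle\mathsf T_z(u(\tau_2)-f_{\tau_1}),g^{\rm lo}\rangle\big|=\Big|\int_J\tilde{\mathcal E}_\tau(u,\mathsf T_{-z}g^{\rm lo})\,d\tau\Big|\le CC_1^2N_I\sqrt\ell.$$

The number $N_I$ depends only on $n$ and the standing constants. Fix a constant $\ell\le1/(2n)$ that makes the right side at most $c_0/2$. The corresponding term with $g^{\rm hi}$ is at most $2C_1\|g^{\rm hi}\|_2\le c_0/2$. Together with positivity, this gives

$$\langle\mathsf T_z\tilde Q_{\tau_2,\tau_1}f_{\tau_1},g_{\tau_2}\rangle\ge c_0\mathbf 1_E(z)\qquad\text{for all $z$ and all such }\tilde Q.\tag{4.5}$$

*Step 3: jumps realise the translation.* Put $b=1/(2K\Lambda)$ and

$$a'(t,x,y)=a(t,x,y)-b\,\frac{\mathbf 1_{\{0<|x-y|\le1\}}}{k_t(y-x)}.$$

By (3.2), $a'$ is a $2\Lambda$-coefficient. Also $a\nu_t^0=a'\nu_t^0+b\pi_t$, which has the form (2.5). Take $j$ from Lemma 3.1 for the parameters $\ell,R_0$. Keep only the $j$-th term in Lemma 2.2, and use (4.5):

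$$\langle Q_{1,0}f_0,g_0\rangle=\langle Q_{\tau_2,\tau_1}f_{\tau_1},g_{\tau_2}\rangle\ge e^{-2b\kappa}\,\frac{b^j}{j!}\,c_0\,\pi_J^{*j}(E)\ge c.\qquad∎$$

## 5. The estimate for normalised families

**Proposition 5.1.** *For a $\kappa$-normalised family and any $\Lambda$-coefficient, $P_{1,0}$ has a kernel, and*

$$cW(x-y)\le P_{1,0}(x,y)\le CW(x-y)\quad\text{a.e.}$$

*The kernel has integral $1$ in each variable.*

*Proof.* Apply Lemma 2.2 to the decomposition $a\nu_t=a\nu_t^0+a\mu_t$. Each $P^\omega_{1,0}$ is a small-jump solution operator with a $\Lambda$-coefficient. By Propositions 4.1 and 4.2 and Lemma 3.3, its kernel satisfies

$$c\,\mathbf 1_{B_{d+1}}(x-y)\le P^\omega_{1,0}(x,y)\le Ce^{-\eta_0|x-y|}\le CW(x-y),$$

uniformly in $n$ and $\omega$. Lemma 2.2 therefore places $P_{1,0}$ between the operators of convolution with

$$c\sum_{n\ge0}\frac{\Lambda^{-n}}{n!}\,\mu^{*n}*\mathbf 1_{B_{d+1}}\qquad\text{and}\qquad C\sum_{n\ge0}\frac{\Lambda^n}{n!}\,\mu^{*n}*W.$$

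Since $\mu\le m$, Lemma 3.3 gives $\mu^{*n}*W\le C^nW$. So the second sum is at most $CW$. In particular $P_{1,0}$ has a bounded kernel. The first sum is at least $cW$, because

$$W=\sum_{n=0}^d\binom dn\,\mu^{*n}*\pi_{[0,1]}^{*(d-n)}*\mathbf 1_{B_1}\le C\sum_{n=0}^d\mu^{*n}*\mathbf 1_{B_{d+1}}.$$

The last assertion follows from Lemma 2.2, Proposition 4.1 and time reversal. ∎

## 6. Proof of Theorem 1.1

From now on constants depend only on $d,\alpha_\pm,K,\Lambda,\varrho$.

### 6.1 Following the characteristics

Rescale time, replacing $(A,\nu)$ by $(TA,T\nu)$. This does not change $\Pi_T$, so we may assume $s=0$ and $t=1$. Substitute

$$z=e^{(1-\tau)A}x,\qquad v(\tau,z)=e^{-(1-\tau)\operatorname{tr}A}\,u(\tau,x).$$

Then (1.3) becomes the equation of Section 2, with a new $\Lambda$-coefficient and with

$$\nu_\tau=(e^{(1-\tau)A})_\#\nu.$$

Lemma 2.1 gives existence and uniqueness. The kernels are related by $\Gamma(1,x;0,y)=P_{1,0}(x,e^Ay)$. For $a\equiv1$, equation (2.4) reads $\partial_\tau\hat v=-\psi_\tau\hat v$, so $P_{1,0}$ is convolution with $p_T$.

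Admissibility is preserved, with the same $K$ and $\alpha_\pm$, by every invertible linear map $G$. Indeed, $G_\#\nu$ has radial density $k(G^{-1}h)/k(G^{-1}h/|h|)$. Its spherical measure is the image of $|G\theta|^{-1}k(\theta/|G\theta|)\,\sigma(d\theta)$ under $\theta\mapsto G\theta/|G\theta|$.

Put

$$\varphi(\xi)=\int1\wedge(\xi\cdot h)^2\,\nu(dh),\qquad\varphi_\tau(\xi)=\varphi(e^{(1-\tau)A^\top}\xi),\qquad\Phi_I=\int_I\varphi_\tau\,d\tau.$$

The function $\varphi$ is continuous and satisfies

$$\varphi\Big(\sum_{j=1}^nc_j\xi_j\Big)\le n\sum_{j=1}^n(1\vee c_j^2)\,\varphi(\xi_j),\qquad\varphi(\lambda\xi)\ge K^{-1}\lambda^{\alpha_-}\varphi(\xi)\quad(\lambda\ge1).\tag{6.1}$$

The first inequality holds for the integrand, and the second follows from (1.2). The functions $\varphi_\tau$ and $\Phi_I$ inherit these properties.

**Lemma 6.1.** *For intervals $J\subset I\subset[0,1]$ and all $\xi$,*

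$$|I|\sup_{\tau\in I}\varphi_\tau(\xi)\le C\,(|I|/|J|)^{2d-1}\,\Phi_J(\xi).$$

*Proof.* Parametrising $I$ by $[0,1]$ multiplies $A$ by $|I|\le1$. So assume $I=[0,1]$. By Cayley–Hamilton, the curve $\xi(\tau)=e^{(1-\tau)A^\top}\xi$ solves a monic linear differential equation of order $d$. Its coefficients are real scalars bounded in terms of $d$ and $\varrho$.

Let $y_0,\dots,y_{d-1}$ be the scalar solutions with $y_l^{(j)}(0)=\delta_{jl}$. They are bounded in $C^d[-1,1]$, and

$$\xi(\tau)=\sum_{l=0}^{d-1}y_l(\tau-\tau_0)\,\xi^{(l)}(\tau_0).$$

For $j<d$, the $j$-th forward difference quotient of $y_l$ at $0$ with step $\epsilon$ is $\delta_{jl}+O(\epsilon)$. For $\epsilon\le\epsilon_0(d,\varrho)$ this matrix has a bounded inverse. The derivatives $\xi^{(l)}(\tau_0)$ are then bounded combinations of the difference quotients of $\xi(\cdot)$ at $\tau_0$. Hence, for $\tau\in[0,1]$,

$$\xi(\tau)=\sum_{j=0}^{d-1}c_j\,\xi(\tau_0+j\epsilon)\qquad\text{with scalars }|c_j|\le C\epsilon^{1-d}.$$

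Take $\epsilon=\min(\epsilon_0,1/d)|J|$, apply (6.1), and average over $\tau_0\in[\inf J,\inf J+\epsilon]$. ∎

If $\Phi_I(\xi)=0$, then $\xi\perp e^{(1-\tau)A}\operatorname{supp}\nu$ for all $\tau\in I$. By analyticity and (H), $\xi=0$. With (6.1), this shows that $U_I=\{\Phi_I\le1\}$ is a compact neighbourhood of $0$. Define the norm

$$\|h\|_I=\max_{\xi\in U_I}|\xi\cdot h|.$$

**Lemma 6.2.** *For every interval $I\subset[0,1]$ there are linear coordinates on $\mathbb R^d$ in which*

$$\max_i|h_i|\le\|h\|_I\le\sum_i|h_i|$$

*and the time-rescaled family $(|I|\,\nu_{\inf I+|I|\tau})_{\tau\in[0,1]}$ is $\kappa$-normalised. Here $\kappa=\kappa(d,\alpha_\pm,K,\varrho)$.*

*Proof.* Choose $\xi_1,\dots,\xi_d\in U_I$ maximising $|\det(\xi_1,\dots,\xi_d)|$, and use the coordinates $h_i=\xi_i\cdot h$. In the dual coordinates $e_i\in U_I$, and Cramer's rule gives $U_I\subset[-1,1]^d$. This proves the bounds on the norm.

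Rescale time so that $I=[0,1]$. Let $\sigma_\tau$ be the spherical measures in the new coordinates. By (3.2) and Lemma 6.1,

$$c\,\sigma_\tau(\mathbb S)\le\nu_\tau(|h|>1)\le\sum_i\varphi_\tau(e_i)\le C.$$

Let $|\xi|=1$. Then $2\sqrt d\,\xi\notin U_I$, so $\Phi_I(\xi)\ge1/(4d)$ by (6.1). Lemma 6.1, (3.2) and Hölder's inequality give, for $J\subset I$,

$$c|J|^{2d-1}\le\Phi_J(\xi)\le C\int_J\!\int|\xi\cdot\theta|^{\alpha_-}\,d\sigma_\tau\,d\tau\le C\Big(\int_J\!\int(\xi\cdot\theta)^2\,d\sigma_\tau\,d\tau\Big)^{\alpha_-/2}.$$

This proves (3.1). ∎

### 6.2 The two-sided bounds

Under a linear change of coordinates, all terms in (1.4) and (1.5) acquire the same Jacobian. So we may use the coordinates of Lemma 6.2 for $I=[0,1]$. Apply Proposition 5.1 to the given coefficient and to $a\equiv1$:

$$P_{1,0}(x,y)\asymp W(x-y)\asymp p_T(x-y)\quad\text{a.e.}$$

This is (1.4) almost everywhere. The Fourier transform of $p_T$ is integrable, so $p_T$ is continuous. By the second inequality of Lemma 3.3, $p_T\asymp W$ everywhere.

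The set $D=D_T$ is the unit ball of $\|\cdot\|_{[0,1]}$, so $B_{1/\sqrt d}\subset D\subset[-1,1]^d$. Hence $|D|\asymp1$, and $M_T\asymp m|_{D^c}$ by (3.2). Lemma 3.3 gives, for $n\le d$,

$$M_T^{*n}*\mathbf 1_{2dD}\le C\,m^{*n}*W\le CW.$$

Conversely, $m\le CM_T+m|_D$ and $B_1\subset dD$. Expanding $m^{*d}$ gives $W\le C\sum_{n\le d}M_T^{*n}*\mathbf 1_{2dD}$. This proves (1.5).

A fixed non-degenerate stable measure is $\kappa$-normalised in the original coordinates for some $\kappa$. In that case $p\asymp W$ is Corollary 1.4.

### 6.3 Continuity

It remains to find a Hölder continuous version of the kernel, for which (1.4) then holds everywhere. We use Nash's overlap argument. Let $\gamma=\alpha_-/2<1$, and write $P_I=P_{t',s'}$ for $I=[s',t']$.

By Lemma 6.2, Proposition 5.1 and Lemma 3.3, there are constants $C_2$ and $c_2\in(0,\frac12]$, independent of $I$, with the following property. For $x,x'$ outside a null set, $P_I(x,\cdot)$ is a probability density,

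$$\int\|x-y\|_I^\gamma\,P_I(x,y)\,dy\le C_2,$$

and

$$\int P_I(x,y)\wedge P_I(x',y)\,dy\ge c_2\qquad\text{if }\|x-x'\|_I\le1.$$

Put $\delta=c_2/(2+4C_2)$. Suppose that $I'$ immediately precedes $I$, and $|I|=\epsilon|I'|$ with $\epsilon$ small. Lemma 6.1 on $I'\cup I$ gives $\Phi_I\le C\epsilon\,\Phi_{I'}$. By (6.1), $\|h\|_{I'}\le(C\epsilon)^{1/2}\|h\|_I$. Fix $\epsilon\le\frac12$ so small that $\|h\|_{I'}^\gamma\le\delta\|h\|_I^\gamma$.

Let $[u]_I$ be the least $L$ such that $|u(x)-u(x')|\le L(1+\|x-x'\|_I^\gamma)$ for all $x,x'$ outside a null set. Let $(Y,Y')$ be a maximal coupling of $P_I(x,\cdot)$ and $P_I(x',\cdot)$, and put $r=\|x-x'\|_I$. Then $\mathbb P(Y\ne Y')\le(1-c_2)(1+r^\gamma)$, both for $r\le1$ and for $r>1$. For bounded $u$,

$$|P_Iu(x)-P_Iu(x')|\le[u]_{I'}\big(\mathbb P(Y\ne Y')+\delta(r^\gamma+2C_2)\big)\le\Big(1-\frac{c_2}2\Big)[u]_{I'}(1+r^\gamma).$$

Thus $[P_Iu]_I\le(1-c_2/2)[u]_{I'}$.

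Given $n$, divide $[0,1]$ into consecutive intervals $I_0,\dots,I_n$ with $|I_j|=\epsilon^j|I_0|$. Lemma 6.1 gives $\Phi_{[0,1]}\le C^{n+1}\Phi_{I_n}$. The second inequality of (6.1) then gives $\|h\|_{I_n}\le C^{n+1}\|h\|_{[0,1]}$, with a larger $C$. Since $[P_{I_0}f]_{I_0}\le2\|f\|_\infty$, we obtain

$$|P_{1,0}f(x)-P_{1,0}f(x')|\le2\|f\|_\infty\Big(1-\frac{c_2}2\Big)^n\Big(1+C^{n+1}\|x-x'\|_{[0,1]}^\gamma\Big)$$

for every $n$. Optimising in $n$ shows that $P_{1,0}$ maps $L^\infty$ boundedly into a Hölder space.

The same argument applies on subintervals and to the adjoints. Now $P_{1,0}(\cdot,y)=P_{1,1/2}[P_{1/2,0}(\cdot,y)]$, and the inner kernel is bounded. So $P_{1,0}(x,y)$ is Hölder continuous in $x$, uniformly for a.e. $y$. By time reversal the same holds with $x$ and $y$ exchanged. Hence the kernel has a jointly Hölder continuous version. This completes the proof of Theorem 1.1. ∎

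**Remark 6.3 (non-symmetric $Z$).** The hypothesis of the conjecture forces $\nu\asymp\check\nu$, where $\check\nu$ is the reflection of $\nu$. The conclusion also holds when $Z$ is strictly stable but not symmetric, with constants that may depend on $Z$.

Let $\nu_s=\nu+\check\nu$, and let $W$ be its profile from Section 3. By Corollary 1.2 and scaling, it suffices to show that the density $p^Z$ of $Z_1$ is comparable to $W$. By Lemma 3.3, $W*\rho\ge c_\rho W$ for every probability measure $\rho$.

Since $\nu\ge c\nu_s$, the variable $Z_1$ is the sum of a symmetric stable variable with Lévy measure $c\nu_s$ and an independent variable with some law $\rho$. Hence $p^Z\asymp W*\rho\gtrsim W$. On the other hand, $p^Z*\check p^Z$ is the symmetric stable density with Lévy measure $\nu_s$. Therefore

$$W\asymp p^Z*\check p^Z\asymp(W*\check p^Z)*\rho\gtrsim W*\rho\asymp p^Z.$$
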